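\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Epi}{\operatorname{Epi}}
\newcommand{\epi}{\operatorname{epi}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Surface-like quotients]{Surface-like Quotients and Representation Varieties of Finitely Presented Groups}
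\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely presented residually finite group with first $L^2$-Betti number $b>0$ has subgroups, of large index $k$, which map onto a free group of rank at least $(b-\eps)k$ with a few surfaces attached. We deduce lower bounds of Fuchsian type for representation varieties and finite simple quotients, uniform in the target, and show that there are at least $(n!)^{b-o(1)}$ subgroups of index at most $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group and $G$ a connected semisimple real algebraic group. We write $X_{\Gamma,G}$ for the variety $\Hom(\Gamma,G)$, and $X^{\epi}_{\Gamma,G}$ for the Zariski closure of the set of homomorphisms $\Gamma\to G(\bbR)$ with Zariski-dense image.

If $\Gamma$ is a cocompact oriented Fuchsian group, the Euler characteristic determines how many representations it has. Larsen and Lubotzky \cite{LL} proved that
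$$\dim X^{\epi}_{\Gamma,G}=(1-\chi(\Gamma))\dim G+O(\rank G)$$
for split simple $G$ and, apart from six groups $\Gamma$, for compact simple $G$. Liebeck and Shalev \cite{LS1,LS2} proved that $|\Hom(\Gamma,G)|=|G|^{1-\chi(\Gamma)+o(1)}$ for symmetric groups $G$ and, in genus at least two, for all finite simple groups. The proofs depend on the shape of the surface relation, through Weil's deformation theory or Frobenius's character formula. In this paper we show that, on passing to a subgroup of finite index, lower bounds with asymptotically the same exponent hold for every finitely presented residually finite group. The role of $-\chi(\Gamma)$ is played by the first $L^2$-Betti number.

It costs nothing to allow all finitely generated groups. Set
$$b(\Gamma):=\liminf_N\frac{b_1(N)}{[\Gamma:N]},$$
where $N$ runs over the directed set of normal subgroups of finite index and $b_1(N)=\dim H_1(N,\bbQ)$. If $\Gamma$ is finitely presented and residually finite, then $b(\Gamma)=b_1^{(2)}(\Gamma)$ by L\"uck's approximation theorem \cite{Lu1}. For a Fuchsian group $b(\Gamma)=-\chi(\Gamma)$. For any group with $d$ generators and $m$ relations, $b(\Gamma)\ge d-m-1$.

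\begin{defn}
A \emph{capped free group} of rank $E$, with $r$ caps of genus $g$, is a group
\begin{equation}\label{capped}
\Delta=\Bigl\langle x_1,\ldots,x_E,\ y_{jl},z_{jl}\ \Bigm|\ \prod_{l=1}^g[y_{jl},z_{jl}]=w_j\quad(1\le j\le r)\Bigr\rangle,
\end{equation}
where $w_1,\ldots,w_r$ are words in $x_1,\ldots,x_E$.
\end{defn}

A closed orientable surface group of genus $g'>g$ is an example, with one cap and $E=2g'-2g$. Our main result is the following.

\begin{thm}\label{main}
Let $\Gamma$ be finitely generated with $b:=b(\Gamma)>0$, and let $g\ge1$ and $\eps>0$. There exist an integer $r$ and subgroups $H\le\Gamma$ of arbitrarily large finite index such that $H$ maps onto a capped free group of rank
$$E\ge(b-\eps)[\Gamma:H]$$
with $r$ caps of genus $g$.
\end{thm}

If every element of a group $G$ is a product of $g$ commutators, the images of $x_1,\ldots,x_E$ under a homomorphism $\Delta\to G$ can be prescribed at will. A single subgroup $H$ therefore serves for all simple targets.

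\begin{thm}\label{simple}
Let $\Gamma$ be finitely generated with $b:=b(\Gamma)>0$, and let $\eps>0$. There is a subgroup $H$ of finite index $k$ such that:
\begin{enumerate}
\item $\dim X^{\epi}_{H,G}\ge(b-\eps)k\dim G$ for every connected semisimple real algebraic group $G$;
\item $\dim X_{H,G}\ge(b-\eps)k\dim G$ for every connected semisimple group $G$ over an algebraically closed field of any characteristic;
\item $|\Epi(H,G)|\ge|G|^{(b-\eps)k}$ for every non-abelian finite simple group $G$.
\end{enumerate}
If $\Gamma$ is finitely presented and virtually RFRS, then $H$ can be chosen so that the three opposite inequalities also hold, with $b+\eps$ in place of $b-\eps$.
\end{thm}

The RFRS condition is recalled in \S\ref{s:hnn}. It holds virtually for all virtually special groups, and so for all cubulated hyperbolic groups \cite{Ag1,Ag2}.

For permutation representations, the conclusion concerns $\Gamma$ itself. Let $s_n(\Gamma)$ be the number of subgroups of index at most $n$.

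\begin{thm}\label{growth}
For every finitely generated group $\Gamma$,
$$s_n(\Gamma)\ge(n!)^{b(\Gamma)-o(1)}.$$
If $b(\Gamma)>0$, then also $|\Hom(\Gamma,S_n)|\ge(n!)^{1+b(\Gamma)-o(1)}$.
\end{thm}

Both exponents are attained by Fuchsian groups \cite{LS1,MS}.

Some comments on the hypotheses are in order. The caps in Theorem~\ref{main} cannot be omitted, since a free quotient of a surface group of genus $g'$ has rank at most $g'$, which is half of what is required. One cannot take $H=\Gamma$ in Theorem~\ref{simple}, since the $(2,3,7)$ triangle group has no non-trivial homomorphism to $A_5$. For infinitely presented groups one cannot replace $b(\Gamma)$ by $b_1^{(2)}(\Gamma)$ in Theorem~\ref{main}, because of the torsion groups of L\"uck and Osin \cite{LO}.

The closest earlier results for general groups concern largeness. Baumslag and Pride \cite{BP} showed that a group of deficiency at least two virtually maps onto a non-abelian free group. Howie \cite{Ho} gave a homological criterion for this, and Lackenby \cite{La} proved it for finitely presented, virtually residually $p$ groups with $b_1^{(2)}>0$. Largeness yields the lower bounds of Theorems~\ref{simple} and~\ref{growth} with some positive constant in place of $b$. As surface groups show, free quotients cannot yield the correct constant.

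For Fuchsian groups, the results of \cite{LL,LS2} and their refinements \cite{LST,LTT} have better error terms than ours and do not require passing to a subgroup. We do not recover those results.

The proof of Theorem~\ref{main} has two parts. In \S\ref{s:hnn} we show that $\Gamma$ virtually maps onto a free-by-cyclic group with almost no loss in $b$. The main input is Kielak's theorem on Novikov rings of RFRS groups \cite{Ki}, which he used to prove virtual fibring when $b_1^{(2)}=0$. We combine it with rewriting of paths in the manner of Bieri, Neumann and Strebel \cite{BNS}, and with the idea from \cite{BP} of killing generators at certain levels of a cyclic cover. Kielak and Linton \cite{KL} and Fisher \cite{Fi} showed that certain two-dimensional groups with $b_2^{(2)}=0$ are virtually free-by-cyclic. We need only a quotient, and assume nothing in degree two.

In \S\ref{s:caps} and \S\ref{s:close} we construct finite covers of a complex for this quotient. They consist of one or two long chains with free fundamental group, together with a bounded part in which the monodromy at the ends of the chains is absorbed by commutators. Theorems~\ref{simple} and~\ref{growth} are deduced in \S\ref{s:simple}.

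We write $[y,z]=y^{-1}z^{-1}yz$, and $d(\Gamma)$ for the minimal number of generators. A \emph{labelling} of a graph by a group $G$ assigns an element of $G$ to each oriented edge, with opposite edges receiving inverse elements. The label of a path is the product of the labels of its edges. A \emph{$G$-bundle} is a principal bundle for the discrete group $G$, and every labelling defines one.

\section{Free-by-Cyclic Quotients}\label{s:hnn}

A group $\Pi$ is \emph{RFRS} \cite{Ag1} if it has a chain $\Pi=\Pi_0\ge\Pi_1\ge\cdots$ of normal subgroups of finite index, with trivial intersection, such that $\Pi_{i+1}$ contains the kernel of $\Pi_i\to H_1(\Pi_i,\bbQ)$. The property passes to subgroups, and a non-trivial RFRS group has $H_1(\Pi,\bbQ)\ne0$. Our first step is a reduction to such groups.

\begin{lem}\label{rfrs}
Let $\Gamma$ be finitely generated and $0<\eps<b(\Gamma)$. Some subgroup $N$ of finite index has an RFRS quotient $\Pi$ with $b_1^{(2)}(\Pi)\ge(b(\Gamma)-\eps)[\Gamma:N]$.
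\end{lem}

\begin{proof}
Choose a normal subgroup $N$ of finite index such that $b_1(N')\ge(b(\Gamma)-\eps)[\Gamma:N']$ for all $N'\le N$ which are normal and of finite index in $\Gamma$. Put $N_0=N$. Let $\phi_i\colon N_i\to L_i$ be the maximal torsion-free abelian quotient, and put $N_{i+1}=\phi_i^{-1}(2L_i)$. These subgroups are characteristic in $N$, hence normal in $\Gamma$.

For $j\ge i$, the restriction of $\phi_i$ to $N_j$ factors through $\phi_j$, so $\phi_i(N_{j+1})=2\phi_i(N_j)$. Hence $N_\infty:=\bigcap N_j$ lies in every $\ker\phi_i$. It follows that $\Pi:=N/N_\infty$ is RFRS and that $b_1(N_i/N_\infty)=b_1(N_i)$.

For a finitely generated group, $b_1^{(2)}$ is at least the upper limit of the normalized first Betti numbers along any chain of finite index normal subgroups with trivial intersection \cite{LO}. This gives the inequality.
\end{proof}

\begin{defn}
An HNN extension
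$$\Lambda=\langle F,t\mid tat^{-1}=\theta(a),\ a\in A\rangle$$
is \emph{separated} if $F$ is free of finite rank, $A$ and $B:=\theta(A)$ are non-trivial free factors of $F$, and every $F$-conjugate of $A$ meets $B$ trivially. We put $\delta(\Lambda):=\rank F-\rank A\ge1$.
\end{defn}

\begin{thm}\label{hnn}
Let $\Pi$ be a finitely generated RFRS group with $\beta:=b_1^{(2)}(\Pi)>0$, and let $\eps>0$. Some subgroup $\Pi'$ of finite index maps onto a separated HNN extension $\Lambda$, with
$$\delta(\Lambda)=\beta[\Pi:\Pi'],\qquad d(\Pi')\le(\beta+\eps)[\Pi:\Pi'].$$
\end{thm}

We use three known facts about a finitely generated RFRS group $\Pi$. For the first two see \cite{Ki} and \cite[Chapter~10]{Lu2}. The third is \cite[Theorem~5.2]{Ki} for a complex with two terms.
\begin{enumerate}
\item[(K1)] For each subgroup $M\le\Pi$, the ring $\bbQ M$ embeds in its Linnell skew field $D(M)$, and $b_i^{(2)}(M)=\dim_{D(M)}H_i(M,D(M))$.
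\item[(K2)] If $M=K\rtimes\langle t\rangle$ with $\langle t\rangle\cong\bbZ$, then $D(M)$ is the skew field of fractions of the skew Laurent polynomial ring $D(K)[t^{\pm1}]$.
\item[(K3)] Suppose that a square matrix over $\bbQ\Pi$ is invertible over $D(\Pi)$. Then there are a subgroup $M$ of finite index and a non-empty open set $U=-U$ in $H^1(M,\bbR)$ such that the matrix, regarded as a map of free $\bbQ M$-modules, is invertible over the Novikov ring of $(M,\psi)$ for every $\psi\in U$.
\end{enumerate}
Here the Novikov ring consists of the formal sums $\sum_{\gamma\in M}c_\gamma\gamma$, $c_\gamma\in\bbQ$, which for each real $q$ have only finitely many terms with $\psi(\gamma)\le q$.

Choose generators $s_1,\ldots,s_d$ of $\Pi$ with $s_1$ non-zero in $H_1(\Pi,\bbQ)$. Let $\cG$ be the Cayley graph, on which $\Pi$ acts from the left, and let $Z\subset(\bbQ\Pi)^d$ be its module of $1$-cycles. If $M$ has index $k$ in $\Pi$, then $b_1^{(2)}(M)=\beta k$. By (K1), the span of $Z$ in $D(M)^{dk}$ therefore has dimension
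\begin{equation}\label{rankZ}
pk,\qquad\text{where }p:=d-1-\beta.
\end{equation}

As $s_1-1\ne0$, no non-zero vector in the $D(\Pi)$-span of $Z$ is supported on the first coordinate. After renumbering $s_2,\ldots,s_d$, there are thus $p$ cycles whose last $p$ coordinates form an invertible matrix over $D(\Pi)$. We call an edge \emph{axial} if it corresponds to $s_1$, \emph{bound} if it corresponds to one of the last $p$ generators, and \emph{free} otherwise. There are $\beta$ orbits of free edges under $\Pi$.

Apply (K3) to this matrix, and put $k=[\Pi:M]$. The cyclic groups $M\cap\gamma\langle s_1\rangle\gamma^{-1}$, $\gamma\in\Pi$, form finitely many $M$-conjugacy classes. Each has non-zero image in $H_1(M,\bbR)$, because it does so in $H_1(\Pi,\bbR)$. Choose a rational $\psi\in U$ which vanishes on none of them, and rescale it so that $\psi(M)=\bbZ$. Let $K=\ker\psi$.

\begin{lem}\label{levels}
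There are an integer $L$ and an integer-valued function $h$ on the edges of $\cG$, called the \emph{level}, such that $h(\gamma e)=h(e)+\psi(\gamma)$ for $\gamma\in M$ and the following hold.
\begin{enumerate}
\item The ends of a bound edge of level $i$ are joined by a path whose edges have levels in $[i-L,i-1]$.
\item They are also joined by a path whose bound edges have levels in $[i+1,i+L]$ and whose other edges have levels in $[i-L,i+L]$.
\item Every non-zero cycle has a bound edge among its edges of highest level.
\end{enumerate}
\end{lem}

\begin{proof}
Begin with any equivariant $h$, and let $e$ be a bound edge. By (K3), $e$ is the bound part of an infinite linear combination of translates of our $p$ cycles, with only finitely many terms above any given level. Discarding the terms of very low level gives a finite cycle $c_e$ whose bound part is $e$ plus edges of lower level. The opposite Novikov ring gives a finite cycle $c'_e$ whose bound part is $e$ plus edges of higher level. Choose these cycles $M$-equivariantly.

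There are finitely many $M$-orbits of edges. We can therefore subtract a constant from the levels of all free and axial edges so that, for every $e$, the only edge of highest level in $c_e$ is $e$. An edge in the support of a cycle lies on a simple closed path in that support. This gives (1) and (2) for large $L$.

Take the edges of level $0$, modulo $K$, as a $\bbQ M$-basis of the module of $1$-chains. This embeds the module in $D(K)[t^{\pm1}]^{dk}$, where $\psi(t)=1$, and level becomes degree. Suppose that a cycle $c$ violates (3). Then $c$ and the $pk$ cycles $c_e$ belonging to the basis edges have linearly independent leading terms. A linear relation among these cycles over $D(M)$ would, by (K2), give one over $D(K)[t^{\pm1}]$, and its part of highest degree would be a relation among the leading terms. So the $pk+1$ cycles are independent, contrary to (\ref{rankZ}).
\end{proof}

Fix the paths in (1) equivariantly, and let $\cY=K\backslash\cG$. This graph has exactly $\omega:=\beta k$ free edges of each level. Let $\Phi_q$ be the free group on the free edges of $\cY$ of level at least $q$. Killing the letters of level $q$ defines a map $\Phi_q\to\Phi_{q+1}$, and we let $\Phi$ be the inverse limit as $q\to-\infty$.

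A finitely generated subgroup of $\Phi$ embeds in $\Phi_q$ for all sufficiently negative $q$, and in particular is free. Indeed, its images are free groups of bounded rank with surjective maps between them. The ranks stabilize, and the maps are then isomorphisms.

Define a labelling $a_q$ of $\cY$, and hence of $\cG$, by $\Phi_q$. Axial edges and all edges of level less than $q$ receive the label $1$. Each remaining free edge is labelled by itself. By induction on the level, each remaining bound edge receives the label of its path from Lemma~\ref{levels}(1). The label of an edge of level $j$ involves only letters of level at most $j$. The labellings $a_q$ are compatible, so they define a labelling by $\Phi$.

\begin{lem}\label{flat}
Every closed path in $\cG$ has label $1$.
\end{lem}

\begin{proof}
Fix $q$. Let $\cG_q$ be obtained from $\cG$ by deleting the bound edges of level at least $q$. Finitely many substitutions from Lemma~\ref{levels}(1) turn any closed path into a closed path in $\cG_q$ with the same $a_q$-label. By Lemma~\ref{levels}(3), a simple closed path in $\cG_q$ lies entirely below level $q$, so its label is $1$. Every closed path in a graph is homotopic to a product of conjugates of simple closed paths.
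\end{proof}

\begin{proof}[Proof of Theorem~\ref{hnn}]
By Lemma~\ref{flat}, taking the label of a path from $1$ to $\gamma$ defines a homomorphism $\hol\colon K\to\Phi$. Let $\tau$ be the deck transformation of $\cY$ which raises levels by one. It induces an automorphism of $\Phi$, also denoted $\tau$.

Now let $t\in M$ be a power of $s_1$ with $m:=\psi(t)>0$. By the choice of $\psi$, we can take $m$ arbitrarily large. The path from $1$ to $t$ along $s_1$ is axial, so $\hol(t\gamma t^{-1})=\tau^m\hol(\gamma)$. Hence $\Pi':=K\rtimes\langle t\rangle$, which has index $km$ in $\Pi$, maps onto
$$\Lambda:=\hol(K)\rtimes\langle t\rangle.$$

Again by the choice of $\psi$, the axial edges of $\cY$ form finitely many lines, and these contain all the vertices. Contract each line to a point. The resulting graph is connected and has finitely many vertices, and $\tau^m$ fixes the base vertex. Let $\cW_{i,j}$ be the subgraph made up of all vertices, the bound edges with levels in $[i,j]$, and the free edges with levels in $[i-L,j]$. After enlarging $L$, independently of $m$, we may assume that $\cW_{i,j}$ is connected whenever $j-i\ge L$. For such $i,j$, let $K_{i,j}$ be the image of $\pi_1(\cW_{i,j})$ in $K$, and put $S_{i,j}=\hol(K_{i,j})$.

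By Lemma~\ref{levels}(1), the bound edges of level $j+1$ can be replaced by paths in $\cW_{i,j}$. So $K_{i,j+1}$ is generated by $K_{i,j}$ and $\omega$ loops, each of which crosses one free edge $y$ of level $j+1$ once and otherwise stays in $\cW_{j-L,j}$. In $\Phi_q$, these loops have labels $uyu'$, where $u$ and $u'$ involve only letters of level at most $j$, as do the elements of $S_{i,j}$. Taking $q$ very negative, we obtain
\begin{equation}\label{up}
S_{i,j+1}=S_{i,j}*(\text{a free group of rank }\omega).
\end{equation}
By Lemma~\ref{levels}(2), the bound edges of level $i-1$ can be replaced by paths in the union of $\cW_{i,j}$ and the free edges of level $i-1-L$. Thus
\begin{equation}\label{down}
S_{i-1,j}\text{ is generated by $S_{i,j}$ and $\omega$ further elements.}
\end{equation}

Put $\ell=L+1$ and
$$A=S_{0,\ell},\qquad B=\tau^mA=S_{m,m+\ell},\qquad F=S_{0,m+\ell}.$$
By (\ref{up}), $A$ is a non-trivial free factor of $F$, and $\rank F=\rank A+\omega m$. By (\ref{down}), $F$ is generated by $B$ and $\omega m$ further elements. As $B\cong A$, these elements together with a basis of $B$ form a basis of $F$. So $B$ is a free factor too.

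Choose $q$ such that $A$ embeds in $\Phi_q$. Then $B$ embeds in $\Phi_{q+m}$, whereas $A$ has trivial image there once $q+m>\ell$. For large $m$, therefore, every conjugate of $A$ meets $B$ trivially.

The conjugates of $K_{0,m+\ell}$ by $1,t,\ldots,t^{n-1}$ generate $K_{0,nm+\ell}$, and its conjugates by all powers of $t$ generate $K$. So the HNN extension of $F$ along $\tau^m\colon A\to B$ maps onto $\Lambda$. An element of the kernel is conjugate into the subgroup $\langle F,tFt^{-1},\ldots,t^{n-1}Ft^{1-n}\rangle$ for some $n$. This subgroup is generated by $\rank A+n\omega m$ elements and maps onto $S_{0,nm+\ell}$, which is free of that rank. It therefore maps injectively. Hence $\Lambda$ is a separated HNN extension with $\delta(\Lambda)=\omega m=\beta[\Pi:\Pi']$.

Finally, $\Pi'$ is generated by $t$, $K_{0,\ell}$ and $\omega m$ further elements. Since $K_{0,\ell}$ is finitely generated and independent of $m$, the bound on $d(\Pi')$ holds for large $m$.
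\end{proof}

\section{Caps}\label{s:caps}

In this section and the next, $\Lambda$ is a separated HNN extension, $\delta=\delta(\Lambda)$, and $a_1,\ldots,a_r$ is a basis of $A$.

Let $R$ be a rose with fundamental group $F$. Let $\cA\to R$ and $\cB\to R$ be the immersions of the core graphs of $A$ and $B$, and let $f\colon\cB\to\cA$ be a homotopy equivalence inducing $\theta^{-1}$. Attach $\cB\times[0,1]$ to $R$, at one end by $\cB\to R$ and at the other by $\cB\to\cA\to R$. The resulting complex $X$ has fundamental group $\Lambda$.

We recall how its finite covers are built. Via $f$, each connected finite cover $\cD$ of $\cA$ or of $\cB$ corresponds to a cover $\cD^*$ of the other graph, its \emph{partner}. Bundles on $\cD$ correspond to bundles on $\cD^*$. If $R'\to R$ is a finite cover, its \emph{lower} and \emph{upper elevations} are the components of $R'\times_R\cA$ and $R'\times_R\cB$ respectively.

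A \emph{precover} consists of finitely many connected finite covers of $R$, called \emph{pieces}, and a matching of some of their upper elevations with some of their lower elevations, in which each matched pair is identified as a pair of partners. We regard it as a space by inserting a cylinder for each matched pair. The unmatched elevations form its \emph{boundary}. A precover with empty boundary is a finite cover of $X$. A $G$-bundle on a precover is given by $G$-bundles on the pieces and an isomorphism between their pullbacks for each matched pair.

\begin{prop}\label{cap}
For each $g\ge1$ there is a precover $P$, whose boundary includes two lower elevations $\cA_1,\cA_2$ of degree one, with the following properties.
\begin{enumerate}
\item The pieces can be assigned integer \emph{heights} so that every matching joins an upper elevation at some height $i$ to a lower elevation at height $i+1$.
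\item Let $G$ be any group, and let $u,v\colon A\to G$ be homomorphisms such that each $u(a_j)v(a_j)$ is a product of $g$ commutators. Then there is a $G$-bundle on $P$ which has monodromy $u$ on $\cA_1$ and $v$ on $\cA_2$, and is trivial on the rest of the boundary.
\end{enumerate}
\end{prop}

We need two lemmas. Let $T$ be the universal cover of $R$. By a \emph{strip} we mean an $F$-translate of the minimal subtree of $A$ or of $B$. Free factors are malnormal and $\Lambda$ is separated. Hence all components of $\cA\times_R\cB$, and all non-diagonal components of $\cA\times_R\cA$ and $\cB\times_R\cB$, are finite trees. So there is a constant $\kappa$ such that distinct strips meet in a set of diameter at most $\kappa$, and their stabilizers meet trivially. The elevations of $F'\backslash T$ are the graphs $(F'\cap\Stab S)\backslash S$, one for each $F'$-orbit of strips $S$.

The first lemma uses separability to control how elevations meet, in the manner of Haglund and Wise \cite{HW}.

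\begin{lem}\label{embed}
Let $\cC$ be a connected finite cover of $\cA$ or $\cB$, and let $\rho\ge0$. There is a connected finite cover $R'\to R$ which has $\cC$ as an elevation, embedded in $R'$, with the following property. For every other elevation $\cD$, the preimage of $\cC$ in $\cD$ is either empty or a tree of diameter at most $\kappa$, and the ball of radius $\rho$ in $\cD$ about any vertex of this preimage is a tree.
\end{lem}

\begin{proof}
Write $\cC=C\backslash S_0$, where $S_0$ is a strip and $C$ has finite index in its stabilizer. We claim that some subgroup $F'\ge C$ of finite index in $F$ satisfies:
\begin{enumerate}
\item[(i)] every $\gamma\in F'$ for which $\gamma S_0$ is within distance $2\rho+1$ of $S_0$ lies in $C$;
\item[(ii)] strips which meet $S_0$ and are $F'$-equivalent are $C$-equivalent.
\end{enumerate}
Finitely generated subgroups of $F$, and products of two such subgroups, are closed in the profinite topology \cite{RZ}. Take $F'=NC$, where $N$ is normal of finite index. Condition (i) excludes finitely many double cosets $C\gamma C$ with $\gamma\notin C$, so it holds when $N$ is small enough. The strips which meet $S_0$ form finitely many $C$-orbits. If $S$ and $\gamma S$ represent different orbits, then $\gamma\notin C\Stab S$, and so $\gamma\notin NC\Stab S$ when $N$ is small enough. This gives (ii).

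Put $R'=F'\backslash T$. By (i), the elevation defined by $S_0$ is $\cC$, and it embeds in $R'$. Any other elevation $\cD$ whose image meets $\cC$ is defined by a strip $S\ne S_0$ which meets $S_0$.

If $\gamma\in F'$ and $S$ meets $\gamma S_0$, then (ii) gives $c\in C$ with $\gamma c\in\Stab S$, and $S\cap\gamma S_0=\gamma c(S\cap S_0)$. So the preimage of $\cC$ in $\cD$ is the image of the tree $S\cap S_0$. A non-trivial element of $F'\cap\Stab S$ does not lie in $C$. By (i), it moves $S\cap S_0$ to distance more than $2\rho+1$ from itself. Both assertions follow.
\end{proof}

Let $W$ be the free product of the groups of order two generated by the elements of
$$\Sigma=\{\sigma_{j,l}\mid 1\le j\le r,\ 1\le l\le4g\}.$$
Call a $W$-labelling \emph{sparse} if its labels lie in $\Sigma\cup\{1\}$ and edges with different non-trivial labels are at distance greater than $\kappa$.

\begin{lem}\label{spread}
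There exists $\rho$ with the following property. Let $\cD$ be a connected finite cover of $\cA$ or $\cB$, and let $o$ be a vertex whose $\rho$-ball is a tree. Suppose that $\cD$ is labelled by elements of $W$ of length at most $4g$, and that the labels are trivial outside the $\kappa$-ball about $o$. Then the corresponding bundle on $\cD^*$ is defined by a sparse labelling.
\end{lem}

\begin{proof}
Choose $f$ and a homotopy inverse so that they send vertices to vertices and edges to edge paths. Their lifts to universal covers are equivariant quasi-isometries. The induced homotopy equivalence $\cD^*\to\cD$ is therefore a quasi-isometry with constants independent of $\cD$.

Choose a vertex $o^*$ of $\cD^*$ whose image is at bounded distance from $o$, and pull back the labelling. There are constants $\kappa'$ and $s$, independent of $\cD$ and $\rho$, such that the new labels are trivial outside the $\kappa'$-ball about $o^*$, and every path of length $\kappa'$ has a label of length at most $s$. Put
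$$\rho'=\kappa'+(s+2)(\kappa+2).$$
A short essential loop at $o^*$ would give a short essential loop at $o$. So for $\rho$ large enough, the $\rho'$-ball about $o^*$ is a tree, which we root at $o^*$.

For each vertex $x$ at depth $\kappa'$, write the label of the path from $o^*$ to $x$ as a product of at most $s$ elements of $\Sigma$. Put the $i$th factor on all the edges which lie beyond $x$ and lead from depth $\kappa'+i(\kappa+2)$ to the next depth. Give all other edges of $\cD^*$ the label $1$. This labelling is sparse.

The old and new labellings give the same label to the path from $o^*$ to any vertex at depth $\rho'$, and both are trivial outside the $\rho'$-ball. They therefore differ by a change of trivialization at the interior vertices of the ball, and define isomorphic bundles.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cap}]
Define $\phi\colon A\to W$ by $\phi(a_j)=\sigma_{j,1}\cdots\sigma_{j,4g}$. We choose the basis $a_1,\ldots,a_r$, once and for all, to be the one given by a maximal tree of $\cA$. Then $\phi$ is the monodromy of a labelling of $\cA$ by elements of length at most $4g$.

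Apply Lemma~\ref{embed} to $\cC=\cA$, with $\rho$ as in Lemma~\ref{spread}, to obtain a piece $R_0$. Extend the labelling to $R_0$ by $1$. Let $\cD$ be any other elevation of $R_0$ whose image meets $\cA$. By Lemma~\ref{spread}, the induced bundle on $\cD^*$ is defined by a sparse labelling. Apply Lemma~\ref{embed} to $\cD^*$ to obtain a new piece $R_\cD$, extend the sparse labelling to $R_\cD$ by $1$, and match $\cD$ with $\cD^*$.

Doing this for every such $\cD$ gives a precover $P_0$ with a $W$-bundle. Its pieces are arranged in a tree, so they can be assigned heights. The boundary includes $\cA$, with monodromy $\phi$. The other boundary elevations of $R_0$ are trivially labelled. On a boundary elevation of $R_\cD$, all non-trivial labels lie in a tree of diameter at most $\kappa$ which maps into $\cD^*$. By sparseness these labels are equal. Thus on every boundary elevation except $\cA$, the monodromy group is contained in a conjugate of $\langle\sigma\rangle$ for some $\sigma\in\Sigma$.

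Let $P\to P_0$ be the double cover defined by the homomorphism $W\to\bbZ/2$ which is non-trivial on each element of $\Sigma$. It inherits the heights. As $4g$ is even, the preimage of $\cA$ consists of two copies $\cA_1$ and $\cA_2$.

Now let $G$, $u$ and $v$ be given. Let $\eta$ be the element of $G\wr\bbZ/2$ which interchanges the two factors. For $x\in G$, the element $\iota(x):=(x,x^{-1})\eta$ has order two, and
$$\iota(x)\,\iota(y^{-1})\,\iota(z)\,\iota(yz)=(x,\,x^{-1}[y,z]).$$
Multiply $g$ such expressions, taking $x=u(a_j)$ in the first and $x=1$ in the others. Since $u(a_j)v(a_j)$ is a product of $g$ commutators, we can in this way write $(u(a_j),v(a_j))$ as a product of $4g$ elements $\iota(x)$. So there is a homomorphism $W\to G\wr\bbZ/2$, compatible with the maps to $\bbZ/2$, whose composite with $\phi$ is $(u,v)$.

The group $G\wr\bbZ/2$ acts on $G\sqcup G$, commuting with right multiplication by $G$. The associated bundle over $P_0$ with fibre $G\sqcup G$ is therefore a $G$-bundle over $P$. Its monodromies on $\cA_1$ and $\cA_2$ are $u$ and $v$. On any other boundary elevation of $P$, the monodromy comes from the intersection of a conjugate of some $\langle\sigma\rangle$ with the kernel of $W\to\bbZ/2$, and this intersection is trivial.
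\end{proof}

\section{Closing Up}\label{s:close}

We next embed $P$ in a finite cover. Because both $A$ and $B$ are free factors, this can be done by a finite form of Poincar\'e recurrence.

\begin{lem}\label{complete}
\begin{enumerate}
\item A precover whose pieces can be assigned heights, as in Proposition~\ref{cap}(1), is contained in a finite cover of $X$.
\item For every $s$ there is a connected precover $Q$ whose boundary consists of one upper and one lower elevation, both of degree one, and which has $s$ cylinders whose simultaneous removal leaves it connected.
\end{enumerate}
\end{lem}

\begin{proof}
For $k\ge1$, form the directed graph with vertex set $\Hom(A,S_k)$ which has, for each $\alpha\in\Hom(F,S_k)$, an edge from $\alpha|_A$ to $\alpha\circ\theta$. Since $A$ and $B$ are free factors of corank $\delta$, every in-degree and every out-degree equals $(k!)^\delta$. In a finite directed graph with this property, every directed path extends to a closed directed path. A closed directed path defines a finite cover of $X$: take the covers of $R$ given by its edges, and match the upper elevations of each with the lower elevations of the next.

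(1) Every action of $A$ on a finite set extends to $F$. So each connected finite cover of $\cA$ is the only lower elevation of some piece of the same degree. The same holds for $\cB$ and upper elevations. By attaching such pieces repeatedly, we can arrange that all unmatched upper elevations are at the greatest height and all unmatched lower elevations at the least height. The total degree $k$ of the pieces of a given height is then constant. If we number the sheets compatibly with the matchings, the precover becomes a directed path in the graph above. Close up this path.

(2) Put $k=s+1$. As $\delta\ge1$, there is a transitive $\alpha\colon F\to S_k$ which is trivial on $A$. Extend this edge to a closed directed path. In the resulting cover, the piece given by $\alpha$ has $k$ lower elevations of degree one. Removing the $k$ corresponding cylinders leaves a connected space, since from any other piece one can descend to this one. Obtain $Q$ by removing just one of them.
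\end{proof}

\begin{prop}\label{covers}
For each $g\ge1$ there are $\nu\in\{1,2\}$ and an integer $D$ such that, for every $n\ge1$, the group $\Lambda$ has a subgroup of index $\nu n+D$ which maps onto a capped free group of rank $\nu n\delta$ with $r$ caps of genus $g$.
\end{prop}

\begin{proof}
Take $P$ from Proposition~\ref{cap}. Match $\cA_1$ and $\cA_2$ with the upper elevations of two new copies $R_1$ and $R_2$ of $R$. By Lemma~\ref{complete}(1), the result lies in a finite cover of $X$. Keep the component which contains $R_1$. Put $\nu=2$ if it contains $R_2$, and $\nu=1$ otherwise.

For $i\le\nu$, replace $R_i$ by a chain of $n$ copies of $R$, in which the upper elevation of each copy is matched with the lower elevation of the next. Cut the cylinder at the bottom of the first chain, and insert the precover $Q$ of Lemma~\ref{complete}(2), with $s=2gr$. This gives a connected cover $X_n$ of degree $\nu n+D$, where $D$ does not depend on $n$.

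The fundamental group of a chain is the free product of the bottom copy of $A$ and a free group of rank $n\delta$. Put $E=\nu n\delta$. Killing the bottom copy of $A$, map the group of the first chain onto the free group on $x_1,\ldots,x_{n\delta}$. If $\nu=2$, map that of the second chain in the same way onto the free group on $x_{n\delta+1},\ldots,x_E$. The monodromies at the tops of the chains are homomorphisms $u$ and $v$ from $A$ to the free group on $x_1,\ldots,x_E$. If $\nu=1$, take $v$ to be trivial.

Let $\Delta$ be the group (\ref{capped}) with $w_j=u(a_j)v(a_j)$. We have defined $\Delta$-bundles on the chains, and Proposition~\ref{cap}(2) extends them over the part of $P$ which lies in $X_n$. Put the trivial bundle on all other pieces. Every cylinder over which the bundle is not yet defined joins two elevations with trivial bundles. So we obtain a $\Delta$-bundle on $X_n$, and the gluing along each of these last cylinders may be altered by an arbitrary element of $\Delta$.

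It remains to make the monodromy $\pi_1(X_n)\to\Delta$ surjective. Choose the base point in the first chain, so that the image contains $x_1,\ldots,x_{n\delta}$.

No cylinder separates $X_n$. Indeed, in each piece the degrees of the upper elevations and of the lower elevations have the same sum, so the degrees define a positive circulation on the graph of pieces. If $\nu=2$, there is therefore a path from the base point to the second chain which crosses the cylinder at the bottom of that chain exactly once. We may choose it to avoid the $2gr$ distinguished cylinders of $Q$. By altering the gluing along the bottom cylinder we can prescribe the parallel transport along this path. We can thus arrange that the image contains $x_{n\delta+1},\ldots,x_E$.

For each distinguished cylinder of $Q$, choose a loop in the union of $Q$ and the first chain, joined at the bottom of that chain, which crosses this cylinder once and avoids the others. By altering the gluings along these $2gr$ cylinders, we can give the loops the monodromies $y_{jl}$ and $z_{jl}$. This does not affect the earlier choices.
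\end{proof}

The main theorem follows by combining these results.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\eps<b$. Lemma~\ref{rfrs} gives a subgroup $N$ and an RFRS quotient $\Pi$ with $\beta\ge(b-\eps/2)[\Gamma:N]$. Take $\Pi'\to\Lambda$ from Theorem~\ref{hnn}. Let $H\le N$ be the preimage of the subgroup of $\Lambda$ given by Proposition~\ref{covers}. It maps onto a capped free group of rank $E=\nu n\beta[\Pi:\Pi']$, and the number of caps is independent of $n$. Moreover,
$$\frac{E}{[\Gamma:H]}=\frac{\beta}{[\Gamma:N]}\cdot\frac{\nu n}{\nu n+D},$$
which exceeds $b-\eps$ for all large $n$.
\end{proof}

\section{Simple Groups and Subgroup Growth}\label{s:simple}

Let $b=b(\Gamma)>0$ and $0<\eps<b$. By Theorem~\ref{main}, applied with $g=2$ and $\eps/2$, there is a subgroup $H$ of index $k$ which maps onto a group $\Delta$ as in (\ref{capped}), with
\begin{equation}\label{E}
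E-3\ge(b-\eps)k.
\end{equation}
Choose preimages $h_i\in H$ of the $x_i$. For any group $G$, a tuple in $G^E$ is the image of $(h_1,\ldots,h_E)$ under some homomorphism $H\to G$, provided that the value of each $w_j$ on the tuple is a product of two commutators.

\begin{proof}[Proof of Theorem~\ref{simple}]
Every element of a non-abelian finite simple group $G$ is a commutator \cite{LOST}, and $G$ is generated by two elements. Send $h_1,h_2$ to a generating pair and the other $h_i$ to arbitrary elements. This gives at least $|G|^{E-2}$ epimorphisms and proves (3).

Over an algebraically closed field, every element of a connected semisimple group is a commutator \cite{Re}. So the evaluation morphism $X_{H,G}\to G^E$ is surjective, which proves (2).

Now let $G$ be real. The commutator morphism is dominant and $G(\bbR)$ is Zariski-dense, so the set of commutators in $G(\bbR)$ has non-empty interior in the real topology. This set is closed under inversion. The products of two commutators therefore fill a neighborhood of $1$. Hence there is a neighborhood $\Omega$ of $1$ such that every tuple in $\Omega^E$ comes from a homomorphism $H\to G(\bbR)$.

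By Kuranishi's theorem \cite{Ku}, $\Omega$ contains two elements which generate a dense subgroup of $G(\bbR)^\circ$, and hence a Zariski-dense subgroup of $G$. Send $h_1,h_2$ to these. The image of $X^{\epi}_{H,G}$ under evaluation at $h_3,\ldots,h_E$ then contains $\Omega^{E-2}$, which is Zariski-dense in $G^{E-2}$. This proves (1).

Finally, suppose that $\Gamma$ is finitely presented and virtually RFRS. It is residually finite, so $b=b_1^{(2)}(\Gamma)$. In the proof of Theorem~\ref{main} we may then take $N=\Pi$ to be an RFRS subgroup of finite index, with $\beta=b[\Gamma:\Pi]$. Theorem~\ref{hnn} allows us to assume that $d(\Pi')\le(b+\eps)[\Gamma:\Pi']$. By Schreier's inequality, $d(H)\le(b+\eps)k$. The upper bounds follow, since $\Hom(H,G)$ embeds in $G^{d(H)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
There is nothing to prove if $b=0$. Otherwise take $H$ as above, and put $m=\lfloor n/k\rfloor$. For $m\ge5$ there are at least $(m!/2)^{E-2}$ epimorphisms $H\to A_m$. Each subgroup of index $m$ in $H$ is the stabilizer of $1$ in exactly $(m-1)!$ transitive actions on $\{1,\ldots,m\}$. So the number of subgroups of index $km$ in $\Gamma$ is at least
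$$\frac{(m!/2)^{E-2}}{(m-1)!}=(m!)^{E-3+o(1)}=(n!)^{(E-3)/k+o(1)}.$$
By (\ref{E}), and since $\eps$ is arbitrary, this gives the first assertion.

Each of these subgroups yields $(km-1)!=(n!)^{1+o(1)}$ transitive actions of $\Gamma$ on $\{1,\ldots,km\}$. Adding fixed points turns them into distinct homomorphisms to $S_n$, which gives the second assertion.
\end{proof}

\end{document}
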